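\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\FF}{\mathbb F}\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}\newcommand{\TT}{\mathbb T}
\newcommand{\cO}{\mathcal O}\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}\newcommand{\cL}{\mathcal L}
\newcommand{\fM}{\mathfrak M}\newcommand{\fm}{\mathfrak m}
\newcommand{\x}{\mathbf x}\newcommand{\y}{\mathbf y}
\newcommand{\w}{\mathbf w}\newcommand{\e}{\mathbf e}
\renewcommand{\v}{\mathbf v}\renewcommand{\b}{\mathbf b}
\newcommand{\one}{\mathbf 1}\newcommand{\vp}{\varpi}
\newcommand{\ve}{\varepsilon}\newcommand{\lle}{\preccurlyeq}
\newcommand{\sums}{\sideset{}{^*}\sum}
\DeclareMathOperator{\disc}{disc}\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\adj}{adj}\DeclareMathOperator{\tr}{tr}
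\DeclareMathOperator{\rad}{rad}\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Fr}{Fr}

\begin{document}
\title[Two quadrics in seven or more variables]{Rational points on intersections of two quadrics over $\FF_q(t)$ in seven or more variables}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
For odd $q$, the Hardy--Littlewood asymptotic formula is established, with a power saving, for every smooth complete intersection of two quadrics $X\subset\PP^{n-1}$ over $\FF_q(t)$ with $n\ge8$. For $n=7$ it is shown to hold once the planes contained in $X$ are removed, and this removal is necessary. The previous range was $n\ge 9$.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Let $K=\FF_q(t)$ with $q$ odd, let $\cO=\FF_q[t]$, and let $\TT=\{|x|<1\}$ in the completion $K_\infty$. Let $F_1,F_2\in\cO[x_1,\dots,x_n]$ be quadratic forms defining a smooth complete intersection $X\subset\PP^{n-1}_K$. Fix a monic $N\in\cO$, a vector $\b\in\cO^n$, and a locally constant function $\omega$ of compact support on $K_\infty^n$. We study
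\[
N(P)=\sum_{\substack{\x\in\cO^n,\ \x\equiv\b\bmod N\\F_1(\x)=F_2(\x)=0}}\omega(\x/P),\qquad P\in\cO,\quad |P|\to\infty .
\]
The circle method writes $N(P)$ as the integral over $\TT^2$ of an exponential sum with about $|P|^n$ terms. The expected answer has order $|P|^{n-4}$. Thus even square-root cancellation in this sum is of no use unless $n\ge9$. The purpose of this paper is to treat $n=8$ and $n=7$.

Let us recall what is known. Over $\QQ$, the asymptotic formula is due to Birch \cite{Bir} for $n\ge14$, to Munshi \cite{Mun} for $n\ge11$, and to Li, Rydin Myerson and Vishe \cite{LRV} for $n\ge10$. Recently Kim and Yeon \cite{KY} handled $R$ quadrics in $4R+1$ variables, which gives $n\ge9$. Over $\FF_q(t)$, Vishe \cite{Vis} reached $n\ge9$ by constructing a Farey dissection of $\TT^2$, which Glas \cite{Gla} later applied to a cubic and a quadric. The Hasse principle over $K$ is known for $n\ge6$ by the geometric work of Tian \cite{Tia}. We know of no earlier asymptotic formula for general smooth $X$ with $n=7$ or $8$ over any global field.

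\subsection{Main results}
We replace the Farey dissection by an exact identity with a free parameter. For $u,a\in K_\infty^2$ put $u\wedge a=u_1a_2-u_2a_1$. Call $u\in\cO^2$ \emph{primitive} if its entries are coprime and the first non-zero one is monic. Let $\|\cdot\|$ denote the distance to the nearest integral point.

\begin{theorem}\label{thm:id}
Let $1\le C\le R$ be powers of $q$. For $u$ primitive and $d$ monic put
\[
W_{u,d}(\eta)=\frac{C}{|du|}\one_{\|\eta\|<|u|/(RC)}-\one_{\|\eta\|<1/(R|d|)},\qquad
w_{u,d}(\alpha)=\sums_{k\bmod d}W_{u,d}\Big(u\wedge\alpha-\frac kd\Big).
\]
Then for every $\alpha\in\TT^2$,
\[
1=\frac{C^2}{R}\,\#\{s\text{ monic}:|s|=R,\ \|s\alpha\|<1/C\}-\sum_{|du|<C}w_{u,d}(\alpha).
\]
\end{theorem}

When $n=7$, the variety $X$ contains $64$ planes over $\overline K$. We view a plane $\Pi$ defined over $K$ as a three-dimensional subspace of $K^7$. For large $|P|$ it contributes exactly $\sigma_\Pi|P|^3$ to $N(P)$. Here $\sigma_\Pi=|N|^{-3}\int_{\Pi\otimes K_\infty}\omega$ if $\b\in(\Pi\cap\cO^7)+N\cO^7$, and $\sigma_\Pi=0$ otherwise. The measure gives $\Pi\cap\cO^7$ covolume one.

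\begin{theorem}\label{thm:main}
Let $q$ be odd and let $X\subset\PP_K^{n-1}$ be any smooth complete intersection of two quadrics. If $n\ge8$, then
\[
N(P)=\mathfrak S\mathfrak J|P|^{n-4}+O(|P|^{n-4-1/400}).
\]
If $n=7$, then
\[
N(P)=\Big(\mathfrak S\mathfrak J+\sum_\Pi\sigma_\Pi\Big)|P|^3+O(|P|^{3-1/400}),
\]
where $\Pi$ runs over the planes in $X$ defined over $K$.
\end{theorem}

Here $\mathfrak S$ and $\mathfrak J$ are the usual singular series and singular integral, defined in \eqref{eq:SJ}. They converge absolutely, so the standard positivity criteria apply. Thus $\mathfrak S>0$ if at every prime there is a non-zero integral local zero congruent to $\b$ modulo $N$. Also $\mathfrak J>0$ if $\omega\ge0$ and $\omega$ is positive at a non-zero common zero of $F_1,F_2$.

The theorem gives the formula predicted by Manin and Peyre for every smooth intersection of two quadrics of dimension at least four. Planes over $K$ do occur (see Section \ref{sec:dual}), so $n\ge8$ is the best possible range for the first formula. The threefold case $n=6$ remains open.

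Let us describe the method and its sources. Theorem \ref{thm:id} is a function field form of the divisor switching of Li, Rydin Myerson and Vishe \cite{LRV}, which goes back to Duke, Friedlander and Iwaniec \cite{DFI}. We take $RC\asymp|P|^2$. The works \cite{LRV,Vis} correspond to $C=|P|^{2/3}$. Leung and Pandey \cite{LP}, who treat a particular bilinear system in eight variables, lowered $C$ slightly in order to move the difficulty into the first term, where $L$-functions are available. We use this idea, and lower $C$ almost to $|P|^{1/2}$.

The first term then involves complete sums over numerators. These are governed by the $L$-functions of hyperplane sections of $X$, as in work of Hooley \cite{Hoo} and of Browning and Vishe \cite{BV} on cubic forms. The second term is supported near the rational lines of \cite{Vis}, on each of which we make a double Kloosterman refinement. Generic terms contribute about
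\[
R^{(n-3)/2}\qquad\text{and}\qquad |P|^{n/2-3}C^{(n+10)/4}
\]
respectively. Both can be made smaller than $|P|^{n-4}$ if $n\ge7$, but not if $n=6$.

For $n=7$ there are three further difficulties. Powerful moduli must be handled with essentially no loss (Lemma \ref{lem:max}). A singular quadric of the pencil defined over $K$ can create spurious terms as large as the main term, which we avoid by excising certain rational points. Finally, the planes must be recovered from the dual variety. For this we follow the strategy of Heath-Brown \cite{HB98} and Wang \cite{Wan} for cubic forms.

\section{Auxiliary results for $\FF_q(t)$}
\subsection{Notation}
Vectors carry the maximum norm, $\TT$ has measure one, and $\psi$ is the standard character of $K_\infty/\cO$. Thus $\sum_{|c|<C}\psi(cx)=C\one_{\|x\|<1/C}$ when $C\geq 1$ is a power of $q$. Moduli are monic, and a star restricts a sum to residues coprime to the modulus. For a prime $\vp$ we write $p=|\vp|$, and $\chi$ for the quadratic character modulo $\vp$.

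Put $B=|P|$, which we take large. Implied constants may depend on $q,F_1,F_2,\omega,N$ and $\ve$. We write $A\lle A'$ if $A\ll B^\ve A'$ for every $\ve>0$. A quantity is \emph{negligible} if it is $O(B^{n-4-1/400})$. All polynomials below have size $B^{O(1)}$, and $h$ always denotes a non-zero one. In particular, a factor $O(k^{O(1)})$ for each $\vp^k\|r$ costs $\lle1$ in total.

We use Rankin's trick in the following form.
\begin{itemize}
\item[(R)] Let $g\ge0$ be a multiplicative function of one or two variables. Suppose that its values at powers of $\vp$ of total exponent $k\ge1$ are $O(k^{O(1)})$ for all $\vp$, and $O(k^{O(1)}/p)$ for $\vp\nmid h$. Then the sum of $g$ over arguments of size $B^{O(1)}$ is $\lle1$.
\end{itemize}
For example, there are $\lle1$ moduli $m\mid h^\infty$, and $\sum_m|\rad m|^{-1}\lle1$.

Fix $n_0\ge1$ such that $\omega(\epsilon\x)=\omega(\x)$ whenever $|\epsilon-1|\le q^{-n_0}$. The \emph{class} of a modulus $r$ coprime to $N$ is $(r\bmod N,\ t^{-\deg r}r\bmod t^{-n_0})$. The classes form a fixed finite group. Its characters $\eta$ correspond to rank one sheaves of finite order, unramified outside $N\infty$.

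\subsection{Counting integer points}
\begin{lemma}\label{lem:count}
Let $1\ll U,V\le B^{O(1)}$.
\begin{enumerate}
\item[(i)] An affine variety of dimension $k$ and bounded degree over $\overline K$ has $O(V^k)$ integral points of size $O(V)$. Such a variety over $\overline{\cO/\vp}$ has $O(p^k)$ points modulo $\vp$.
\item[(ii)] A quadratic form over $\cO$ in $k$ variables, of rank at least $3$, has $\lle V^{k-2}$ zeros of size $O(V)$.
\item[(iii)] A sublattice of $\cO^2$ of index $A$ has $O(1+A'/A)$ primitive vectors in a parallelogram of measure $A'$ centred at $0$.
\item[(iv)] If $f$ is a binary form over $\cO$ of fixed positive even degree with $\disc f\ne0$, then $f(u)$ is a non-zero square for $\lle U^{4/3}$ vectors $|u|\le U$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (i) is the trivial bound. For (ii), make a bounded change of variables so that the binary form in $v_1,v_2$ is non-degenerate. Completing squares gives an equation $x_1^2-ex_2^2=Q(v_3,\dots,v_k)$, where $e$ and the form $Q$ are non-zero. A non-zero right-hand side has $\lle1$ representations, by the divisor bound in $K[\sqrt e]$. The right-hand side vanishes $O(V^{k-3})$ times, each giving $O(V)$ zeros. In (iii), either the lattice points in the parallelogram are collinear or their number is $O(A'/A)$.

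For (iv) we use the square sieve \cite{HB84}. Assume $U\ge B^\ve$, and take the primes $\vp\nmid\disc f$ of a fixed size $T\asymp U^{2/3}$. By homogeneity,
\[
\sum_{u\bmod\vp}\chi(f(u))\psi(a\cdot u/\vp)=p\sum_{c\in\PP^1,\ a\cdot c=0}\chi(f(c))-\sum_{c\in\PP^1}\chi(f(c)).
\]
By Weil's bound this is $O(p)$ if $\vp\nmid a$, and $O(p^{3/2})$ otherwise. Completing the sum gives $\sum_{|u|\le U}\big(\frac{f(u)}{\vp\vp'}\big)\ll U^2/T+T^2$ for $\vp\ne\vp'$. A non-zero $f(u)$ has $O(\log B)$ prime factors. Expanding $\sum_u|\sum_\vp(\frac{f(u)}{\vp})|^2$ therefore bounds our count by $\lle U^2/T+T^2$.
\end{proof}

\subsection{Sums over square-free moduli}
We use the trace formula, the Grothendieck--Ogg--Shafarevich formula, and Deligne's theorem that $H^1_c$ of a lisse sheaf of weight $0$ on a curve has weights at most $1$. See \cite{Del} and \cite[Chapters 1--3]{Kat}.

\begin{lemma}\label{lem:RH}
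Let $\cF$ be a lisse $\overline\QQ_2$-sheaf on $\operatorname{Spec}\cO[1/h]$, of bounded rank, pure of weight $0$, and with total Swan conductor $O(\log B)$. Let $\lambda$ be multiplicative and supported on square-free $r$ coprime to $h$, with
\[
\lambda(\vp)=\nu\tr(\Fr_\vp|\cF)+O(p^{-1/2})\qquad(\vp\nmid h)
\]
for a fixed sign $\nu$. If $\nu=-1$ or $H^2_c(\cF)=0$, then $\sum_{|r|=R_0}\lambda(r)\lle R_0^{1/2}$ for $R_0\le B^{O(1)}$.
\end{lemma}
\begin{proof}
Comparing Euler products gives
\[
\sum_r\lambda(r)x^{\deg r}=A(x)\left(\frac{\det(1-x\Fr|H^1_c)}{\det(1-x\Fr|H^2_c)}\right)^{\nu},
\]
with $A$ holomorphic and $O(1)$ for $|x|\le q^{-1/2-\ve}$. By hypothesis the factor from $H^2_c$ is absent or lies in the numerator, so it is $O(1)$ on this disc. We have $\dim H^1_c\ll\log B$. Hence $\tr(\Fr^m|H^1_c)\ll\min(q^m,q^{m/2}\log B)$, by the trace formula and by Deligne's theorem. The logarithm of $\det(1-x\Fr|H^1_c)$ is therefore $O((\log B)^{1-2\ve})$ on the disc. Cauchy's formula completes the proof.
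\end{proof}

\section{Proof of Theorem \ref{thm:id}}
Sum $\psi(s\,c\wedge\alpha)$ over monic $s$ with $|s|=R$ and over $c\in\cO^2$ with $|c|<C$. Summing over $c$ first gives $C^2\#\{s:\|s\alpha\|<1/C\}$. On the other hand, $c=0$ contributes $R$, and every other $c$ is uniquely $eu$ with $u$ primitive. Putting $\beta=u\wedge\alpha$, it remains to show that
\[
\frac1R\sum_{0<|e|<C/|u|}\ \sum_s\psi(se\beta)=\sum_{|d|<C/|u|}w_{u,d}(\alpha).
\]
The sum over $s$ vanishes unless $\|e\beta\|<1/R$. If there is no such $e$, both sides are zero. Otherwise, since $C\le R$, all such $e$ give the same reduced approximation $\beta=k/d+\eta$, with $|\eta|<1/(R|d|)$. This is the only fraction contributing on the right, and on the left we may restrict to $e=d'd$. Put $Z=C/|du|$. Since $|sd\eta|<1$, we have
\[
\sum_{0<|d'|<Z}\psi(sd'd\eta)=Z\one_{|sd\eta|<1/Z}-1=W_{u,d}(\eta)
\]
for every $s$. This proves the theorem. \qed

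\medskip
Following \cite{Vis}, let $L(u,d)$ be the set of reduced fractions $a/r\in(K/\cO)^2$ for which $u\wedge a/r$ has exact denominator $d$. For such a fraction $r=dr'$, and $a$ is a unit multiple of $u$ modulo $r'$. From now on we write
\[
Y=RC,\qquad U=|u|,\qquad Z=C/|du|,
\]
and we let $Q$ be the largest power of $q$ not exceeding $UR^{1/2}$.

\begin{lemma}\label{lem:farey}
For any integrable function $S$ on $K_\infty^2/\cO^2$,
\[
\int_{\TT^2}w_{u,d}S=\sum_{\substack{r=dr'\\|r'|\le Q}}\ \sum_{a/r\in L(u,d)}\ \int_{|z|<U/(|r|Q)}W_{u,d}(u\wedge z)S(a/r+z)\,dz.
\]
Here and below, integrals against $W_{u,d}(u\wedge z)$ are restricted to $|u\wedge z|<ZU/Y$.
\end{lemma}
\begin{proof}
Choose $u'\in\cO^2$ and $e\in K_\infty^2$ with $u\wedge u'=u\wedge e=1$ and $|e|=1/U$. Each point in the support of $w_{u,d}$ is uniquely $\theta u+ku'/d+\eta e$, with $\theta\in K_\infty/\cO$, $k\in(\cO/d)^\times$ and $|\eta|<ZU/Y$. The one-dimensional Farey dissection \cite[Lemma 4.2]{BV} writes $d\theta$ uniquely as $\lambda/r'+z'$, where $|r'|\le Q$, $|r'z'|<1/Q$, and $\lambda\bmod dr'$ is coprime to $r'$. The fractions $(\lambda u+kr'u')/(dr')$ run once through the points of $L(u,d)$ with denominator $dr'$. Our choice of $Q$ gives $Z/Y\le U/(|r|Q)$. Hence $z=z'u/d+\eta e$ runs over the stated region.
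\end{proof}

\section{Background on a pair of quadrics}
\subsection{The determinant form and good primes}\label{sec:det}
Let $M_a$ be the symmetric matrix of $F_a=a_1F_1+a_2F_2$, and put
\[
D(a)=\det M_a,\qquad f_\v(a)=\v^t\adj(M_a)\v .
\]
These are binary forms in $a$, of degrees $n$ and $n-1$. By \cite[Proposition 2.1]{Rei}, smoothness of $X$ implies that $D$ has distinct roots, and that $M_a=A^t\operatorname{diag}(\ell_1(a),\dots,\ell_n(a))A$ over $\overline K$. We may assume $\det A=1$. With $\v'=(A^t)^{-1}\v$ we get
\begin{equation}\label{eq:normal}
f_\v=\sum_iv_i'^2\prod_{j\ne i}\ell_j .
\end{equation}
Put $\Delta=N\disc D$, and call $\vp$ \emph{good} if $\vp\nmid\Delta$. The same description holds modulo a good prime. Over $K$, or modulo a good prime, \eqref{eq:normal} shows the following.
\begin{itemize}
\item[(G1)] We have $f_\v=0$ only if $\v=0$, so $\v\mapsto f_\v$ is a finite map between spaces of dimension $n$. Hence requiring a root of multiplicity $\mu$ is a condition of codimension $\mu-1$ on $\v$, or of codimension $\mu$ if the root is also a root of $D$. For distinct roots the codimensions add.
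\item[(G2)] Suppose that $D(u)=0$, and let $\y$ span $\ker M_u$. Then $f_\v(u)=0$ if and only if $\y\cdot\v=0$. In that case $u$ is a multiple root if and only if $F_u^*(\v)=0$. Here $F_u^*$ is the form of rank $n-1$ on $\y^\perp$ dual to $F_u$.
\end{itemize}
We call a primitive $u$ \emph{singular} if $D(u)=0$. There are at most $n$ of these. We call a multiple root of $f_\v$ \emph{special} if it is a root of $D$.

Since $D$ has simple roots and the minors of $M_a$ of order $n-1$ have no common root, we also have the following at every place, including $\infty$.
\begin{itemize}
\item[(G3)] For $a$ of norm one, the first $n-1$ elementary divisors of $M_a$ have bounded valuation, and are units at good primes. The points of $\PP^1$ where $\ord D\ge j$ lie in $O(1)$ discs of radius $O(p^{-j})$.
\end{itemize}

The conditions that $f_\v$ be a square over the algebraic closure, or have a multiple root at a root of a given factor of $D$, are closed over $\cO[1/\Delta]$. So if $\v\in\cO^n$ fails such a condition, it fails it modulo every $\vp\nmid h$, for some $h$ with $|h|\ll|\v|^{O(1)}$.

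\subsection{The dual variety and the planes}\label{sec:dual}
If $\v=M_u\x$, then writing $M_u=M_{u+\epsilon a}-\epsilon M_a$ gives
\begin{equation}\label{eq:tangent}
f_\v(u+\epsilon a)\equiv D(u+\epsilon a)\big(F_u(\x)-\epsilon F_a(\x)\big)\pmod{\epsilon^2}.
\end{equation}

\begin{lemma}\label{lem:dual}
There are $O(V^{n-2})$ vectors $\v\in\cO^n$ with $|\v|\ll V$ and $\disc f_\v=0$.
\end{lemma}
\begin{proof}
By (G1) and Lemma \ref{lem:count}(i), we may assume that $f_\v$ has exactly one multiple root, which is double and not special. It is defined over $K$, since $q$ is odd. So $f_\v(a)=(u\wedge a)^2g(a)$, with $u$ primitive and $D(u)\ne0$. By Gauss's lemma $g$ has integral coefficients of size $O(V^2/U^2)$. In particular $U\ll V$.

Put $\x=M_u^{-1}\v$ and $\x'=A\x$, so that $v_i'=\ell_i(u)x_i'$. Write $\ell_i(a)=a\wedge u^{(i)}$. Evaluating \eqref{eq:normal} at $u^{(i)}$ gives $x_i'^2\prod_{j\ne i}\ell_j(u^{(i)})=g(u^{(i)})$. Hence $\x$ has bounded denominator and $|\x|\ll V/U$. By \eqref{eq:tangent}, $F_1(\x)=F_2(\x)=0$. The number of $\v$ is thus $\ll\sum_u(V/U)^{n-2}\ll V^{n-2}$.
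\end{proof}

\begin{lemma}\label{lem:planes}
Let $n=7$. Then $f_\v$ is a square over $\overline K$ if and only if $\v\in\Pi^\perp$ for one of the $64$ planes $\Pi\subset X_{\overline K}$. The resultant $\Res(D,f_\v)$ does not vanish identically on any $\Pi^\perp$, but it vanishes where two of them meet. If $\Pi$ is defined over $K$ and $\v\in\Pi^\perp\cap\cO^7$, then $-f_\v$ is a square over $\cO$.
\end{lemma}
\begin{proof}
Up to the square of a constant, $f_\v(a)$ is the determinant of $F_a$ on $\v^\perp$. If $\Pi\subset\v^\perp$, this $6\times6$ matrix has a zero $3\times3$ corner, so its determinant is minus a square. With Gauss's lemma, this proves one implication and the last assertion.

Over $\overline K$ we may take $\ell_i=a_1-\lambda_ia_2$. Put $\delta_i=\prod_{j\ne i}(\lambda_i-\lambda_j)$. By interpolation, $f_\v(T,1)=g(T)^2$ if and only if $v_i'=g(\lambda_i)/\sqrt{\delta_i}$ for some choice of the square roots. As $g$ runs over polynomials of degree at most $3$, we obtain $64$ spaces of dimension $4$. They meet only where some $v_i'=0$. We have $\sum_i\lambda_i^k/\delta_i=0$ for $k\le5$. So their orthogonal complements are the spaces $\{(g_1(\lambda_i)/\sqrt{\delta_i})_i:\deg g_1\le2\}$, and these lie in $X$.
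\end{proof}

In particular, for distinct $\lambda_1,\dots,\lambda_7\in K$, the smooth variety $\sum x_i^2/\delta_i=\sum\lambda_ix_i^2/\delta_i=0$ contains planes defined over $K$.

\section{Activation of the circle method}
We have $N(P)=\int_{\TT^2}S(\alpha)\,d\alpha$, where $S(\alpha)=\sum_{\x\equiv\b\bmod N}\omega(\x/P)\psi(F_\alpha(\x))$. For a reduced fraction $a/r$, Poisson summation gives
\begin{equation}\label{eq:poisson}
S(a/r+z)=B^n\sum_{\v\in\cO^n}G(a/r,\v)\,I\Big(P^2z,\frac{P\v}{rN}\Big),
\end{equation}
where
\[
G(a/r,\v)=\frac1{|rN|^n}\sum_{\substack{\x\bmod rN\\\x\equiv\b\bmod N}}\psi\Big(\frac{F_a(\x)}r-\frac{\v\cdot\x}{rN}\Big),\qquad
I(\zeta,\xi)=\int\omega(\x)\psi(F_\zeta(\x)+\xi\cdot\x)\,d\x .
\]
Put $\widehat\omega(\xi)=I(0,\xi)$. We always write $\zeta=P^2z$ and $H=\max(1,|\zeta|)$.

\subsection{First bounds for the sums and integrals}
Let $G_0$ be the sum $G$ in the case $N=1$. Detecting the congruence by additive characters gives
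\begin{equation}\label{eq:untwist}
G(a/r,\v)=|N|^{-n}\sum_{\substack{\e\bmod N\\r\e\equiv\v\bmod N}}\psi(-\e\cdot\b/N)\,G_0\Big(a/r,\frac{\v-r\e}N\Big).
\end{equation}

\begin{lemma}\label{lem:mult}
Let $a\bmod r$ run over the residues coprime to $r$ whose image lies in a prescribed subset of $\PP^1(\cO/\vp^k)$ for each $\vp^k\|r$. Then $\sum_aG_0(a/r,\w)$ is the product of the corresponding local sums. Each local sum is unchanged when $\w$ is multiplied by a unit.

If $r=r_0m$ with $\gcd(r_0,mN)=1$, then $\sum_aG(a/r,\v)$ is the product of $\sum_aG_0(a/r_0,\v)$ and a second factor. This factor depends only on $r_0\bmod N$ and $\v\bmod mN$. It is a bounded linear combination of sums $\sum_aG_0(a/m,\w)$ with $N\w\equiv\v\bmod m$.
\end{lemma}
\begin{proof}
Apply the Chinese remainder theorem, and absorb all units by rescaling $\x$ and $a$. Then use \eqref{eq:untwist}.
\end{proof}
The condition $a/r\in L(u,d)$ is of this type.

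\begin{lemma}\label{lem:gauss}
We have $G(a/r,\v)\ll|r|^{-n/2}|\gcd(r,D(a))|^{1/2}$ and $\sum_a^*|G(a/r,\v)|\lle|r|^{2-n/2}$. For $r=dr'$ we have
\[
\sum_{a/r\in L(u,d)}|G(a/r,\v)|\lle|r|^{-n/2}|d|^2|r'|\,|\gcd(r',D(u))|^{1/2},
\]
and this sum vanishes unless $\gcd(r',D(u))\mid f_\v(u)$.
\end{lemma}
\begin{proof}
Squaring shows that $|G_0(a/r,\w)|^2\le|r|^{-n}\#\ker(M_a\bmod r)$, and that $G_0=0$ unless $\w$ lies in the image of $M_a$ modulo $r$. The first bound now follows from (G3). If $G\neq0$, then $\v\equiv N\w$ lies in this image as well, so $\gcd(r,D(a))\mid f_\v(a)$. This gives the last assertion.

Let $\vp^k\|r$ and $\vp^{e'}\|r'$. There are at most $p^{2k-e'}$ relevant $a\bmod\vp^k$. For $e'<j\le k$, at most $O(p^{2k-j})$ of them have $\vp^j\mid D(a)$, and there are none unless $\vp^{e'}\mid D(u)$. Hence
\begin{equation}\label{eq:gcdavg}
\sum_a|\gcd(\vp^k,D(a))|^{1/2}\ll kp^{2k-e'}|\gcd(\vp^{e'},D(u))|^{1/2}.
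\end{equation}
With $e'=0$ this also applies to the sum over all $a$ coprime to $\vp$.
\end{proof}

\begin{lemma}\label{lem:int}
We have $I(\zeta,\xi)=0$ unless $|\xi|\ll H$. Moreover
\[
I(\zeta,\xi)\ll\min\big(H^{-(n-1)/2},|D(\zeta)|^{-1/2}\big),
\]
and $I(\zeta,\xi)=I(\epsilon^2\zeta,\epsilon\xi)$ whenever $|\epsilon-1|\le q^{-n_0}$.
\end{lemma}
\begin{proof}
The function $\omega(\x)\psi(F_\zeta(\x))$ is invariant under translations of size a small multiple of $1/H$, which gives the first claim. Squaring gives $|I|^2\ll\operatorname{meas}\{|\x|\ll1:|M_\zeta\x|\ll1\}$, and the bound follows from (G3). For the last claim, replace $\x$ by $\epsilon\x$.
\end{proof}

\subsection{The main term}
Let $\gamma$ be a small fixed power of $q$. Let $\fM$ be the union of the disjoint arcs $\{a/r+z:|rz|<\gamma/B\}$ with $|r|\le\gamma B$, and let $\fm$ be its complement. On these arcs only $\v=0$ contributes to \eqref{eq:poisson}. Put
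\begin{equation}\label{eq:SJ}
\mathfrak S=\sum_r\sums_{a\bmod r}G(a/r,0),\qquad\mathfrak J=\int_{K_\infty^2}I(\zeta,0)\,d\zeta .
\end{equation}
The terms with $|r|=R_1$ contribute $O(R_1^{3-n/2+\ve})$ to $\mathfrak S$. By (G3) and homogeneity, the shell $|\zeta|=H$ contributes $O(H^{2-n/2})$ to $\mathfrak J$. Both bounds hold with absolute values. Therefore
\begin{equation}\label{eq:major}
\int_\fM S=\mathfrak S\mathfrak JB^{n-4}+O(B^{n-9/2+\ve}).
\end{equation}

\subsection{Preparation of the error term}
Choose a power of $q$, say $Y\asymp B^2$, such that $Y\ge B^2$ and $|F_i(\x)|<Y$ whenever $\omega(\x/P)\ne0$. Then $S$ and $\one_\fM$ are invariant under translation by $|z|<1/Y$. Write $Y=RC$, where
\[
(R,C)\asymp\begin{cases}(B^{1.49},B^{0.51})&\text{if }n=7,\\(B^{1.39},B^{0.61})&\text{if }n\ge8.\end{cases}
\]
Theorem \ref{thm:id} gives
\begin{equation}\label{eq:minor}
\int_\fm S=R^{-3}\sum_{|s|=R}\ \sum_{\substack{a'\bmod s\\a'/s\in\fm}}S(a'/s)-\sum_{|du|<C}\int_\fm w_{u,d}S .
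\end{equation}
Put $E_0=B^{1/100}$. If $n=7$, let $\cL$ be the union of the $L(u,d)$ with $u$ singular and $|d|\le E_0$. If $n\ge8$, let $\cL=\emptyset$. Define
\begin{align*}
\cE_1&=\frac{B^n}{R^2}\sum_{\gamma B<|r|\le R}\frac1{|r|}\sum_{\v\ne0}\widehat\omega\Big(\frac{P\v}{rN}\Big)\sums_{a/r\notin\cL}G(a/r,\v),\\
\cE_2&=B^n\sum_{|du|<C}\sum_{\substack{r=dr'\\|r'|\le Q}}\sum_{\v\ne0}\ \sum_{a/r\in L(u,d)}G(a/r,\v)\int_{|z|<U/(|r|Q)}W_{u,d}(u\wedge z)I\Big(\zeta,\frac{P\v}{rN}\Big)dz .
\end{align*}
The definition of $W_{u,d}$ shows that for every $H\ge1$,
\begin{equation}\label{eq:Wint}
\int_{|\zeta|\le H}|W_{u,d}(u\wedge z)|\,dz\ll B^{-4}ZH .
\end{equation}

\begin{lemma}\label{lem:prep}
The difference between $\int_\fm S$ and $\cE_1-\cE_2$ is negligible.
\end{lemma}
\begin{proof}
A reduced fraction $a/r$ with $|r|\le R$ has $R/|r|$ representations $a'/s$. So the first term of \eqref{eq:minor} differs from $\cE_1$ in three ways, which we treat in (a)--(c). We treat the second term in (d).

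(a) \emph{Points of $\cL\cap\fm$.} Here $n=7$. Write such a point as $\theta u+ku'/d$, and apply Dirichlet's theorem to $\theta$ with denominators up to $B$. This expresses the point as $a/r+z$ with $|r|H\ll E_0B$. Since it lies in $\fm$, we also have $|r|H\gg B$. So \eqref{eq:poisson} has $O(E_0^7)$ terms, each of size $O(B^7(|r|H)^{-3})=O(B^4)$. For each $u$ and $d$ there are at most $R^2$ pairs $(s,a')$. The total is $O(B^4E_0^8/R)$.

(b) \emph{The terms with $\v=0$ and $|r|>\gamma B$.} By Lemma \ref{lem:gauss} these contribute $\lle B^{n-4}C^2B^{2-n/2}$.

(c) \emph{Points $a'/s\in\fM\setminus\cL$ other than centres of arcs.} Write $a'/s=a/r+c/(rs)$, with $c=ra'-sa\ne0$. Given $a/r$ and $c$, the residue of $s$ modulo $r$ is determined. Let $u$ be the primitive vector parallel to $c$, and define $d$ by $a/r\in L(u,d)$. Since $r\mid c\wedge a$, we have $c=d'du$. Also $a'/s\in L(u,d)$, and $|\zeta|\asymp CU|d'|/|r'|$. Summing the bound $I\ll H^{-3}$ over $d'\ne0$, we see that the total is
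\[
\lle B^{n-4}C^2\sum_{u,d,r'}|d|^{1-n/2}|r'|^{-n/2}|\gcd(r',D(u))|^{1/2}\min(x,x^3),\qquad x=\frac{|r'|}{CU}.
\]
If $u$ is not singular, the gcd factor is $\lle1$ on average over $r'$. In that case, or if $n\ge8$, the sum over $r'$ is $\lle|d|^{-5/2}(CU)^{-5/2}$. This gives $\lle B^{n-4}C^{-1/2}$ in all. If $n=7$ and $u$ is singular, the sum over $r'$ is $\ll|d|^{-5/2}C^{-2}$. But then $|d|>E_0$, and we get $\lle B^3E_0^{-3/2}$.

(d) \emph{The lines.} On the major arc around $a/r$, the function $w_{u,d}$ equals $W_{u,d}(u\wedge z)$ if $a/r\in L(u,d)$, and vanishes otherwise. Indeed, $|u\wedge z|$ and $1/(R|d|)$ are both less than $1/|rd|$. By Lemma \ref{lem:farey}, we must therefore compare two sums of the terms $\v=0$ over pairs $(a/r,z)$. One has the range in that lemma, and the other has the range defining $\fM$.

A pair lying in only one of these ranges has $|r|H\gg R^{1/2}$. Fix $u$, $d$, $|r|$ and $H$. By \eqref{eq:Wint} and Lemmas \ref{lem:gauss} and \ref{lem:int}, the contribution is $\lle B^{n-4}Z(|r|H)^{2-n/2}$. If $u$ is singular, the exponent becomes $(5-n)/2$. We have $\sum_{u,d}Z\lle C^2$, and the singular $u$ contribute $\lle C$ to this sum. So the total is
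\[
\lle B^{n-4}\big(C^2R^{1-n/4}+CR^{(5-n)/4}\big).
\]
All four bounds are negligible.
\end{proof}

\section{Bounds for complete exponential sums}
For $c\in\PP^1(\cO/\vp^k)$ define
\[
T_k(c,\v)=p^{k(n-3)/2}\sums_{\lambda\bmod\vp^k}G_0(\lambda c/\vp^k,\v),\qquad
\Lambda(r,\v)=|r|^{(n-3)/2}\sums_{a\bmod r}G(a/r,\v).
\]
Define $\Lambda_0$ in the same way as $\Lambda$, using $G_0$. It is multiplicative, and $\Lambda_0(\vp^k,\v)=\sum_cT_k(c,\v)$. For every prime and $k=e+e'$, \eqref{eq:gcdavg} gives
\begin{equation}\label{eq:triv}
\sum_{c\equiv u\bmod\vp^{e'}}|T_k(c,\v)|\ll kp^{(e-e')/2}|\gcd(\vp^{e'},D(u))|^{1/2},\qquad\sum_c|T_k(c,\v)|\ll kp^{k/2}.
\end{equation}

\subsection{Good primes}
\begin{lemma}\label{lem:local}
Let $\vp$ be good. Roots of $f_\v$ and $D$ are taken modulo $\vp$.
\begin{enumerate}
\item[(i)] If $\vp\nmid D(c)$, then
\[
T_1(c,\v)=\begin{cases}p^{-1}\chi\big((-1)^{(n-1)/2}f_\v(c)\big)&n\text{ odd},\\p^{-3/2}\chi\big((-1)^{n/2}D(c)\big)\,(p\one_{\vp\mid f_\v(c)}-1)&n\text{ even}.\end{cases}
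\]
If also $\vp\nmid f_\v(c)$, then $T_k(c,\v)=0$ for $k\ge2$.
\item[(ii)] Let $\vp\mid D(c)$. Then $T_1(c,\v)=0$ unless $c$ is a root of $f_\v$. At a root it is $O(p^{-1/2})$ for even $n$. For odd $n$ it is $O(1/p)$ at a simple root and $O(1)$ at a multiple root. If $k\ge2$, $\vp^k\mid D(c)$ and $c$ is a simple root, then $T_k(c,\v)=0$.
\item[(iii)] If $\vp\nmid\v$, then
\[
\sum_c|T_k(c,\v)|\ll_k1+\max p^{\,i/2-\max(j,\lceil i/\mu\rceil)}.
\]
The maximum is over the roots of $f_\v$, with $\mu$ the multiplicity, and over $0\le j\le k$ and $1\le i\le k+j$. Here $j=0$ unless the root is a root of $D$, and $i$ is even if $n$ is odd.
\end{enumerate}
\end{lemma}
\begin{proof}
Lift $c$ to $\cO_\vp^2$ so that $j=\ord_\vp D(c)\le k$. A positive proportion of the lifts have this property. Diagonalise $F_c$ over $\cO_\vp$, with $n-1$ unit coefficients. In these coordinates the sum over $\x$ vanishes unless $\vp^j\mid v_n$. In that case $y=-f_\v(c)/4D(c)$ is integral, and completing the square gives
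\[
G_0(\lambda c/\vp^k,\v)=\epsilon\,p^{(j-nk)/2}\chi(\lambda)^{nk-j}\psi(\overline\lambda y/\vp^k),
\]
where $|\epsilon|=1$ and $\epsilon$ is independent of $\lambda$. If $nk-j$ is even, the sum over $\lambda$ is the Ramanujan sum $p^k\one_{\vp^k\mid y}-p^{k-1}\one_{\vp^{k-1}\mid y}$. If $nk-j$ is odd, it is a Gauss sum of modulus $p^{k-1/2}\one_{\vp^{k-1}\|y}$.

Taking $j=0$ gives (i), on using that the square of the quadratic Gauss sum modulo $\vp$ is $\chi(-1)p$. For (ii) take $j=k$. Then $y\equiv-F_c^*(\v)/4\bmod\vp$, and we apply (G2).

In general we find that $|T_k(c,\v)|\ll p^{-k}\sum_ip^{i/2}\one_{\vp^i\mid f_\v(c)}$, summed over $0\le i\le k+j$. If $n$ is odd, then $nk-j\equiv k+j\bmod2$, and only even $i$ are needed. Now average over the lifts. On the residue disc of a root of multiplicity $\mu$, the form $f_\v$ is a unit times a monic polynomial of degree $\mu$. So the set where $\vp^i\mid f_\v(c)$ has measure $O(p^{-\lceil i/\mu\rceil})$ there. The set where $\vp^j\mid D(c)$ has measure $O(p^{-j})$. This proves (iii).
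\end{proof}

We record some consequences for good $\vp$, using Weil's bound where needed.
\begin{itemize}
\item[(S1)] For all $\v$ we have $\Lambda_0(\vp,\v)\ll1$ and $T_1(c,\v)\ll1$. For odd $n$ we even have $\sum_c|T_1(c,\v)|\ll1$.
\item[(S2)] If $n$ is even and $\vp\nmid\v$, then $\Lambda_0(\vp,\v)\ll p^{-1/2}$. If $n$ is odd and $f_\v$ is not a square over $\overline{\cO/\vp}$, then the sum of $T_1(c,\v)$ over all $c$ other than special roots is $O(p^{-1/2})$.
\item[(S3)] If $\vp\nmid\v$, then $\sum_c|T_k(c,\v)|\ll_kp^{(k-1)/2}$. For $k=2$ and odd $n$ this improves to $O(1)$.
\end{itemize}

\subsection{Powerful moduli on average}
\begin{lemma}\label{lem:stat}
Let $\vp$ be any prime and let $1\le l\le k/2$. There is a function $\Psi\ge0$ on $(\cO/\vp^l)^n$, of mean $O(kp^{k/2-2l})$, such that $|\Lambda_0(\vp^k,\w)|\le\Psi(N\w)$. If $\vp\nmid\Delta\disc f_\v$, then $\Lambda_0(\vp^k,\v)=0$ for all $k\ge2$.
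\end{lemma}
\begin{proof}
Consider the sum over $a$ in a fixed class modulo $\vp^{k-l}$. It forces $F_1(\x)\equiv F_2(\x)\equiv0\bmod\vp^l$. Translating $\x$ by multiples of $\vp^{k-l}$ then forces $2M_a\x\equiv\w\bmod\vp^l$. So the class contributes nothing unless $\w\in M_a\mathcal X$ modulo $\vp^l$, where $\mathcal X$ is the set of common zeros modulo $\vp^l$. This condition on $\w$ implies the same condition on $N\w$. We may therefore take $\Psi(\w)$ to be a constant multiple of
\[
p^{-3k/2}\sums_{a\bmod\vp^k}|\gcd(\vp^k,D(a))|^{1/2}\one_{\w\in M_a\mathcal X}.
\]
By orthogonality and \eqref{eq:gcdavg}, $\#\mathcal X\ll p^{l(n-2)}\sum_{j\ge0}(j+1)p^{j(2-n/2)}\ll p^{l(n-2)}$. This bounds the mean. Finally, take $l=1$. If $\v\in M_a\mathcal X$, then $a$ is a multiple root of $f_\v$ modulo $\vp$, by \eqref{eq:tangent}.
\end{proof}

Put $\Lambda^+(m,\v)=\prod_{\vp^k\|m}\max\{|\Lambda_0(\vp^k,\w)|:N\w\equiv\v\bmod\vp^k\}$, where an empty maximum is zero.

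\begin{lemma}\label{lem:max}
Let $(\theta,\tau)=(5/14,n/4)$, or let $n=7$ and $(\theta,\tau)=(0,9/4)$. Then for $1\ll V,R_1\le B^{O(1)}$,
\[
\sum_{|\v|\ll V}\ \max_{|m|\le R_1}\Lambda^+(m,\v)\lle R_1^\theta(V^n+R_1^\tau).
\]
\end{lemma}
\begin{proof}
For each $\vp^k$ we shall find $\Phi=\Phi_{\vp^k}\ge0$, periodic modulo some $\vp^l$, such that
\begin{equation}\label{eq:Phi}
\Lambda^+(\vp^k,\v)\ll p^{\theta k}(1+\Phi(\v)),\qquad\operatorname{mean}\Phi\ll kp^{-1}\min(1,p^{\tau k-nl}).
\end{equation}
This suffices. Indeed, the maximum is then $\lle R_1^\theta\sum_{|m|\le R_1}\prod_{\vp^k\|m}\Phi_{\vp^k}(\v)$. Splitting $\v$ into residue classes modulo $\prod\vp^l$, we see that each $m$ contributes $\lle(V^n+|m|^\tau)/|\rad m|$ to the sum of this product over $\v$. Now apply (R).

If $k=1$, or if $\vp$ is not good and $k\le11$, we take $\Phi=0$.

Consider the first pair $(\theta,\tau)$. For $k=2,3$ take $\Phi=p^{k/2}\one_{\vp\mid\v}$, using (S3) and \eqref{eq:triv}. For $k\ge4$ take $\Phi=p^{-\theta k}\Psi$ with $l=\lfloor k/4\rfloor$. This works because $k/2-2l+1\le5k/14$.

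Now consider the second pair. For $k\ge12$ take $\Phi=\Psi$ with $l=\lceil(k+2)/4\rceil$. Then $k/2-2l\le-1$ and $5l+1\le7k/4$, which is what \eqref{eq:Phi} requires. For $2\le k\le11$ take $l=1$. The term $p^{k/2}\one_{\vp\mid\v}$ has acceptable mean, so assume that $\vp\nmid\v$. Let $j'=\max(j,\lceil i/\mu\rceil)$, and let $e=i/2-j'$ be the integer exponent in Lemma \ref{lem:local}(iii). We have $e\le0$ if $k=2$ or $\mu\le2$.

If $k=3$, then $e\le1$, with equality only at a special root with $\mu\ge4$. By (G1) this gives mean $O(p^{-3})$, which is acceptable.

Let $4\le k\le11$, so that we need mean $O(1/p)$. If $j=0$, then $i\le10$, and so $e\le\lfloor5(\mu-2)/\mu\rfloor\le\mu-2$. If $j\ge1$, then
\[
2e\le\min\big(k-j',(\mu-2)j'\big)\le\frac{11(\mu-2)}{\mu-1}.
\]
This gives $e\le2,3,4,4$ for $\mu=3,4,5,6$, so that $e\le\mu-1$. By (G1) these two situations occur with probability $O(p^{1-\mu})$ and $O(p^{-\mu})$ respectively. In both cases the mean is $O(1/p)$.
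\end{proof}

\section{Contribution of the large moduli}
This section is devoted to the following result.

\begin{lemma}\label{lem:E1}
If $n\ge8$, then $\cE_1$ is negligible. If $n=7$, then $\cE_1-B^3\sum_\Pi\sigma_\Pi$ is negligible.
\end{lemma}

Fix $|r|=R_1\in(\gamma B,R]$ and put $V=R_1/B$. The corresponding part of $\cE_1$ is
\begin{equation}\label{eq:E1dy}
R^{-2}B^nR_1^{(1-n)/2}\sum_{0<|\v|\ll V}\Big(\Sigma(\v)-\sum_u\Sigma_u(\v)\Big),\qquad\Sigma(\v)=\sum_{|r|=R_1}\Lambda(r,\v)\widehat\omega\Big(\frac{P\v}{rN}\Big).
\end{equation}
The terms $\Sigma_u$ occur only for $n=7$ and singular $u$. Here $\Sigma_u$ is the part of $\Sigma$ coming from the $L(u,d)$ with $|d|\le E_0$. These parts do not overlap, since a common point for two different $u$ has $|r|\ll E_0^2$. A set of $\lle V^{n-k}$ vectors, on which the summand is $\lle R_1^\sigma$, contributes
\begin{equation}\label{eq:rule}
\lle R^{-2}B^kR_1^{(n+1)/2+\sigma-k}.
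\end{equation}

\subsection{Vectors off the dual variety}
Assume that $\disc f_\v\ne0$, and put $h=\Delta\disc f_\v$. By (S2), \eqref{eq:triv}, Lemma \ref{lem:stat} and (R), we have $\Sigma(\v)\lle R_1^{1/2}$. By \eqref{eq:rule} this suffices if $n\ge9$, if $n=8$ and $R_1\le B^{4/3}$, or if $n=7$ and $R_1\le B^{1.3}$. For $n=8$ it also suffices for any set of $\lle V^{15/2}$ vectors, which contributes $\lle B^{3.975}$. So for $n=8$ we may assume $\Res(D,f_\v)\ne0$, and we multiply $h$ by this resultant.

In the remaining cases write $r=r_0m$, with $m\mid h^\infty$ and $\gcd(r_0,h)=1$. By Lemmas \ref{lem:mult} and \ref{lem:int}, the summand in $\Sigma(\v)$ is $\Lambda_0(r_0,\v)$ times a function of the class of $r_0$. This function is $O(\Lambda^+(m,\v))$, and we expand it into characters $\eta$. For $\vp\nmid h$, Lemma \ref{lem:local} gives
\[
p^{1/2}\Lambda_0(\vp,\v)=(-1)^n\tr(\Fr_\vp|\cF_\v)+O(p^{-1/2}).
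\]
For $n=7$, the sheaf $\cF_\v$ is the first cohomology of the genus two curve $y^2=-f_\v(a)$, normalised to have weight $0$. For $n=8$, it is the push-forward of the quadratic character $\chi(D)$ from the \'etale cover $f_\v=0$. In this case its trace is
\[
\tau_\v(\vp)=\sum_{c\in\PP^1(\cO/\vp),\ f_\v(c)=0}\chi(D(c)).
\]

In both cases the Swan conductors are at most those of the permutation representation on the roots of $f_\v$. For $n=8$ this is because a quadratic character is tame. For $n=7$, wild inertia acts through groups of odd order, so the conductor can be computed on the $2$-torsion of the Jacobian. That module is a subquotient of the permutation module over $\FF_2$. By the conductor--discriminant formula, the total Swan conductor is therefore $O(\log B)$. The same holds for $\cF_\v\otimes\eta$.

For $n=7$ we have $\nu=-1$, and Lemma \ref{lem:RH} applies to every $\v$. For $n=8$ we claim that $H^2_c(\cF_\v\otimes\eta)\ne0$ for only $\lle V^{15/2}$ vectors, which we may discard. To prove this we may assume $V\ge B^\ve$. The monodromy group is finite of bounded order. So the eigenvalues on $H^2_c$ are $q$ times roots of unity of bounded order. Choose $j$ divisible by all possible orders, such that $T=q^j\asymp V^{1/2}$ and $T^2\le V$. If $H^2_c\ne0$, the trace formula gives
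\[
\Big|\sum_{|\vp|=T}\eta(\vp)\tau_\v(\vp)\Big|\gg T/\log T,
\]
where we put $\tau_\v(\vp)=0$ if $\vp\mid\v$. The function $\tau_\v(\vp)$ is bounded, and is periodic in $\v$ modulo $\vp$. Its mean is $\sum_c\chi(D(c))(p^{-1}+O(p^{-4}))\ll p^{-1/2}$. By the Chinese remainder theorem, the displayed sum has mean square $O(T)$ over $\v$. This proves the claim.

For the remaining vectors, Lemma \ref{lem:RH} gives $\Sigma(\v)\lle\max_{|m|\le R_1}\Lambda^+(m,\v)$. By Lemma \ref{lem:max} they contribute
\[
\lle R^{-2}\big(R_1^{(n+1)/2+\theta}+B^nR_1^{(1-n)/2+\theta+\tau}\big).
\]
For $n=8$ and $R_1>B^{4/3}$, the first pair $(\theta,\tau)$ gives $O(B^{3.972})$. For $n=7$, the first pair gives $O(B^{2.99})$ when $B^{1.3}<R_1\le B^{1.37}$. The second pair gives $O(B^{2.993})$ when $R_1>B^{1.37}$.

\subsection{Vectors on the dual variety}
By Lemma \ref{lem:dual}, we may take $k=2$ in \eqref{eq:rule} for the vectors with $\disc f_\v=0$. By (S1), \eqref{eq:triv} and (R) we may always take $\sigma=1$, which suffices for $n\ge9$. For $n=8$ we use (S2) for primes, (S3) for their squares, and \eqref{eq:triv} for higher powers. This allows $\sigma=5/6$ and gives $O(B^{3.86})$. Lemma \ref{lem:E1} is now proved for $n\ge8$.

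Let $n=7$. For $\vp\nmid\Delta$ and $\vp\nmid\v$, we have
\begin{equation}\label{eq:23}
\sum_c|T_k(c,\v)|\ll kp^{2k/3-1}\qquad(k\ge2).
\end{equation}
This follows from (S3) for $k\le5$ and from \eqref{eq:triv} for $k\ge6$. Below, ``square'' means square over $\overline K$.

(a) \emph{$f_\v$ has two special roots; or $f_\v$ is a square and $\Res(D,f_\v)=0$; or $\v\in\Pi^\perp$ with $\Pi$ not defined over $K$.} By (G1) and Lemma \ref{lem:planes} there are $O(V^3)$ such vectors. In the last case this is because the $K$-points of $\Pi^\perp$ lie in a proper subspace. By (S1), the bound with $\sigma=1$ holds for the whole summand in \eqref{eq:E1dy}. The contribution is $\lle B^4/R$. We exclude these vectors from now on.

(b) \emph{The terms $\Sigma_u(\v)$ where $u$ is not a multiple root of $f_\v$.} Here we include the $\v$ off the dual variety. If $f_\v(u)\ne0$, Lemma \ref{lem:gauss} forces $r'\mid f_\v(u)$. This is impossible, as $|r'|\ge R_1/E_0$ and $|f_\v(u)|\ll V^2$. By (G2), this leaves $O(V^6)$ vectors, for which $u$ is a simple root. Lemma \ref{lem:local}(ii), \eqref{eq:triv} and (R) show that each $d$ contributes $\lle|d|^{1/2}$ to $\Sigma_u(\v)$. The total is $\lle BRE_0^{3/2}$.

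(c) \emph{$f_\v$ is not a square and has no special root.} The same is then true modulo all $\vp\nmid h$, for a suitable $h$. By (S2), \eqref{eq:23} and (R), we have $\Sigma(\v)\lle R_1^{2/3}$. The contribution is $\lle B^2R^{2/3}\ll B^{2.994}$.

(d) \emph{$f_\v$ is not a square and has exactly one special root.} This root is defined over $K$, so it is a singular $u$. By (G2) and Lemma \ref{lem:count}(ii), there are $\lle V^4$ such vectors. Choose $h$ so that the same description holds modulo all $\vp\nmid h$. The difference $\Sigma(\v)-\Sigma_u(\v)$ comes from the $L(u,d)$ with $|d|>E_0$.

Write $r=r_0m$, where $r_0$ is the product of the primes $\vp\|r$ with $\vp\nmid dh$. Then $d\mid m$, so $|m|>E_0$. The factor belonging to $r_0$ is $\lle1$. If $\vp\|m$ and $\vp\nmid h$, the local factor is $\sum_{c\ne u}T_1(c,\v)\ll p^{-1/2}$, by (S2). By \eqref{eq:23} and (R), the factors belonging to all $m$ of a given size $M$ have total $\lle M^{2/3}$. Hence $\Sigma(\v)-\Sigma_u(\v)\lle R_1E_0^{-1/3}$, and the contribution is $\lle B^3E_0^{-1/3}$.

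All of these contributions are negligible.

\subsection{The planes}
It remains to sum $\Sigma(\v)$ over the $\v\in\Gamma=\Pi^\perp\cap\cO^7$ with $\Res(D,f_\v)\ne0$, for each plane $\Pi$ defined over $K$. Let $|r|^2\phi(r)$ be the number of pairs $a\bmod r$ coprime to $r$. Averaging $G(a/r,\v)$ over $\v\in\Gamma$ restricts $\x$ to $\Pi\cap\cO^7$ modulo $rN$, where $F_a$ vanishes. So the mean of $\Lambda_0(r,\cdot)$ on $\Gamma$ is $\phi(r)$, and that of $\Lambda(r,\cdot)$ is $\rho\phi(r)$. Here $\rho=|N|^{-7}$ if $\b\in(\Pi\cap\cO^7)+N\cO^7$, and $\rho=0$ otherwise.

Define $\kappa$ by the Dirichlet convolution $\Lambda_0(\cdot,\v)=\phi*\kappa(\cdot,\v)$. Then $\kappa(m,\cdot)$ is periodic modulo $m$, and it has mean zero on $\Gamma$ if $m\ne1$. Write $r=r_1r_2$, with $r_1\mid N^\infty$ and $\gcd(r_2,N)=1$. Lemma \ref{lem:mult} gives
\[
\Lambda(r,\v)=\Lambda'(r_1,r_2,\v)\sum_{r_0m=r_2}\phi(r_0)\kappa(m,\v),
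\]
where $\Lambda'\lle|r_1|^{1/2}$ is periodic in $\v$ modulo $r_1N$. Let $\Lambda^\sharp$ be the part of this sum with $|r_1m|\le E_0$. Then $\Lambda^\sharp\lle E_0^{1/2}$. By the Chinese remainder theorem, its mean on $\Gamma$ is $\rho\phi(r)\one_{|r_1|\le E_0}$.

Since $-f_\v$ is a square over $\cO$, Lemma \ref{lem:local} gives $\Lambda_0(\vp,\v)=1+O(1/p)$ for $\vp\nmid\Delta\Res(D,f_\v)$. So $\kappa(\vp,\v)\ll1/p$ for these primes. In general $\kappa(\vp^k,\v)\ll\sum_{j\le k}|\Lambda_0(\vp^j,\v)|$. As in (d), \eqref{eq:23} and (R) now give
\[
\sum_{|r|=R_1}|\Lambda(r,\v)-\Lambda^\sharp(r,\v)|\lle R_1E_0^{-1/3}.
\]
We may therefore replace $\Lambda$ by $\Lambda^\sharp$, at a cost $\lle B^3E_0^{-1/3}$. We then extend the sum to all of $\Gamma$, at a cost $\lle B^4E_0^{1/2}/R$. The range $R_1\le BE_0^2$ is negligible, by \eqref{eq:rule} with $k=3$.

For $R_1>BE_0^2$, the function $\widehat\omega(P\v/rN)$ is constant on balls of radius $\gg E_0^2$. Each term of $\Lambda^\sharp$ has a period of size $O(E_0)$. Hence
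\[
\sum_{\v\in\Gamma}\Lambda^\sharp(r,\v)\widehat\omega\Big(\frac{P\v}{rN}\Big)=\rho\phi(r)\one_{|r_1|\le E_0}\frac{|rN|^4}{B^4}\int_{\Gamma\otimes K_\infty}\widehat\omega=\sigma_\Pi\phi(r)\one_{|r_1|\le E_0}\frac{|r|^4}{B^4},
\]
by Fourier inversion. We may drop the conditions $|r_1|\le E_0$ and $|r|>BE_0^2$ with negligible error. The contribution of $\Pi$ to $\cE_1$ becomes $\sigma_\Pi B^3R^{-2}\sum_{|r|\le R}|r|\phi(r)$. Sorting the $R^3$ pairs $(s,a')$ by the reduced denominator of $a'/s$ shows that the last sum equals $R^2$. This completes the proof of Lemma \ref{lem:E1}. \qed

\section{Contribution of the lines and proof of Theorem \ref{thm:main}}
By \eqref{eq:major} and Lemmas \ref{lem:prep} and \ref{lem:E1}, it remains to show that $\cE_2$ is negligible. Fix the sizes $U=|u|$, $E=|d|$, $Q_1=|r'|$ and $H$. There are $\lle1$ choices for them. Then $0<|\v|\ll V$, where $V=EQ_1H/B$. The definition of $Q$ gives $1\ll V\ll C^{1/2}$. Let $\mathcal K(u,\v)$ be the contribution of a pair $(u,\v)$ in this range, and put
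\[
\Lambda_u(d,r',\v)=|r|^{(n-3)/2}\sum_{a/r\in L(u,d)}G(a/r,\v),\qquad r=dr'.
\]

\subsection{A bound for every pair}
\begin{lemma}\label{lem:unif}
We have $\sum_{|d|=E,\,|r'|=Q_1}|\Lambda_u(d,r',\v)|\lle EQ_1^\sigma$ with the following values of $\sigma$:
\begin{enumerate}
\item[(i)] $\sigma=0$ if $f_\v(u)\ne0$, or if $n$ is odd and $D(u)\ne0$;
\item[(ii)] $\sigma=1/2$ if $u$ is not a special root of $f_\v$;
\item[(iii)] $\sigma=1$ in all cases.
\end{enumerate}
\end{lemma}
\begin{proof}
We apply (R) after dividing by $|d||r'|^\sigma$. Let $\vp^e\|d$ and $\vp^{e'}\|r'$. By \eqref{eq:triv} the local term is
\[
\ll(e+e')\,p^{-e/2-(\sigma+1/2)e'}|\gcd(\vp^{e'},D(u))|^{1/2}\le e+e'.
\]
For $(e,e')=(1,0)$ and good $\vp$, it is $O(1/p)$ by (S1). This proves (iii).

In (ii), the only further case needing attention is $(e,e')=(0,1)$. There Lemma \ref{lem:local} gives $T_1(u,\v)\ll p^{-1/2}$ for all $\vp$ not dividing a suitable $h$.

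In (i), take $h=\Delta f_\v(u)$ or $h=\Delta D(u)$ respectively. For $\vp\nmid h$, either the gcd is $1$ or the local term vanishes by Lemma \ref{lem:gauss}. Again only $(0,1)$ needs attention, and Lemma \ref{lem:local}(i) gives $T_1(u,\v)\ll1/p$.
\end{proof}

By \eqref{eq:Wint} and Lemma \ref{lem:int}, it follows that
\[
\mathcal K(u,\v)\lle B^{n-4}\frac CU(BV)^{(3-n)/2}Q_1^\sigma.
\]
Put $\Omega=B^{(n-5)/2}C^{(n+7)/4}$. Then $\Omega\asymp B^{2.785}$ for $n=7$, $\Omega\asymp B^{3.7875}$ for $n=8$, and $\Omega\ll B^{n-4.56}$ for $n\ge9$. Recall that $V\ll C^{1/2}$ and $Q_1\le UR^{1/2}$. So for $k\le3$, a set of $\lle U^jV^{n-k}$ pairs contributes
\begin{equation}\label{eq:rule2}
\lle\Omega\,U^{j-1+\sigma}C^{-k/2}R^{\sigma/2}.
\end{equation}

\subsection{Exceptional pairs}
Suppose first that $f_\v(u)=D(u)=0$, so that $U\ll1$. By (G2) and Lemma \ref{lem:count}(ii), we may take $(k,\sigma)=(1,1/2)$ if $u$ is a simple root, and $(k,\sigma)=(3,1)$ otherwise. The contribution is $\lle\Omega(C^{-1/2}R^{1/4}+C^{-3/2}R^{1/2})$, which is negligible.

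Next suppose that $f_\v(u)=0$ and $D(u)\ne0$. Each $\v$ determines $O(1)$ vectors $u$, and each $u$ confines $\v$ to a non-degenerate quadric. So the number of pairs is
\[
\lle\min(V^n,U^2V^{n-2})\le U^{1/2}V^{n-1/2}.
\]
For odd $n$ they contribute $\lle\Omega$. For even $n$ they contribute $\lle\Omega(R/C)^{1/4}\ll B^{n-4.017}$.

From now on $f_\v(u)\ne0$, so that $\sigma=0$. By Lemma \ref{lem:dual} and (G1), there are $O(V^{n-2})$ vectors with $\disc f_\v=0$ or $\deg\gcd(D,f_\v)\ge2$. They contribute $\lle\Omega U/C\le\Omega$. The singular $u$ also contribute $\lle\Omega$. We discard all these pairs.

If $n$ is odd, we also discard the pairs for which $N'f_\v(u)$ is a square for some divisor $N'$ of $N$, not necessarily monic. By Lemma \ref{lem:count}(iv), they contribute $\lle\Omega C^{1/3}$. This is negligible; for $n=7$ it is $B^{2.955}$.

For each remaining $\v$, write $D=D_1D_2$ over $\cO$, where $D_1$ is the greatest common divisor of $D$ and $f_\v$ over $K$. Thus $D_1$ has degree $0$ or $1$, and the degree is $1$ for $O(V^{n-1})$ vectors. Put
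\[
g=\gcd(D_2(u),f_\v(u)),\qquad\Xi=\max(1,U^n/|D(u)|),\qquad T(u,\v)=\max(|g|,\Xi).
\]
Since $u$ is primitive, $g$ divides $\Res(D_2,f_\v)\ne0$, and so takes $\lle1$ values. By (G3), the condition $g\mid D(u)$ places $u$ in one of $\lle1$ lattices of index $|g|$. Similarly, $\Xi\ge T_0$ places $u$ in one of $O(1)$ parallelograms of measure $O(U^2/T_0)$. Lemma \ref{lem:count}(iii) gives
\[
\#\{u:|u|=U,\ T(u,\v)\ge T_0\}\lle1+U^2/T_0.
\]
By \eqref{eq:rule2}, the pairs with $T(u,\v)>U^2$ contribute $\lle\Omega$, and we discard them too. For each $\v$, the remaining $u$ satisfy
\begin{equation}\label{eq:Tsum}
\sum_uT(u,\v)\lle U^2.
\end{equation}

\subsection{The remaining pairs}
We first improve the bound for the integral. On the region of integration we have $\zeta=\theta u+O(Z)$ for some $\theta\in K_\infty$. If $H$ exceeds a large multiple of $Z\Xi$, then
\[
|D(\zeta)|=|\theta^nD(u)+O(H^{n-1}Z)|\ge H^n/\Xi.
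\]
Otherwise $H^{-(n-1)/2}\ll H^{-n/2}(Z\Xi)^{1/2}$. In either case Lemma \ref{lem:int} gives $I\ll H^{-n/2}(Z\Xi)^{1/2}$. By \eqref{eq:Wint}, the integral over $z$ is
\[
\ll B^{-4}Z^{3/2}\Xi^{1/2}H^{1-n/2}.
\]

Fix $d$, and put $h=\Delta dD(u)f_\v(u)$. Write $r'=r_0m$, with $m\mid h^\infty$ and $\gcd(r_0,h)=1$. There are $\lle1$ choices for $m$. By Lemmas \ref{lem:mult} and \ref{lem:gauss}, the factor of $\Lambda_u$ belonging to $dm$ depends only on the class of $r_0$, and is
\[
\lle E^{1/2}|m|^{-1/2}|\gcd(D(u),f_\v(u))|^{1/2}\ll E^{1/2}|m|^{-1/2}U^{(\deg D_1)/2}|g|^{1/2}.
\]
The integral over $z$ also depends only on the class of $r_0$. This follows from Lemma \ref{lem:int}, since the region and the weight are invariant under $z\mapsto\epsilon^2z$. We expand both functions of the class into characters $\eta$.

By Lemma \ref{lem:local}(i), the factor belonging to $r_0$ is supported on square-free $r_0$. For even $n$ it has modulus $|r_0|^{-3/2}$. For odd $n$ it equals $|r_0|^{-1}\big(\frac{\pm f_\v(u)}{r_0}\big)$. In the latter case, some prime not dividing $N$ divides $f_\v(u)$ to an odd power. So the twist of this quadratic character by $\eta$ is ramified, and Lemma \ref{lem:RH} applies. In both cases the sum over $r_0$ is $\lle(Q_1/|m|)^{-1/2}$.

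We now restore the normalising factor $(EQ_1)^{(3-n)/2}$ and sum trivially over $d$. Since $Z^{3/2}E^2\le(C/U)^2$, we obtain
\[
\mathcal K(u,\v)\lle B^{n-4}(C/U)^2(BV)^{1-n/2}U^{(\deg D_1)/2}\,T(u,\v).
\]
By \eqref{eq:Tsum}, the sum over all remaining pairs is
\[
\lle B^{n-4}C^2(BV)^{1-n/2}\big(V^n+U^{1/2}V^{n-1}\big)\ll B^{n/2-3}C^{(n+10)/4}\ll\Omega.
\]
Thus $\cE_2$ is negligible, and Theorem \ref{thm:main} is proved. \qed

\end{document}
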